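\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\setenumerate[0]{label=(\alph*)}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{question}[subsubsection]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[subsubsection]{Remark}

\newcommand{\QQ}{\mathbf Q}
\newcommand{\RR}{\mathbf R}
\newcommand{\PP}{\mathbf P}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Mscr}{\mathscr M}
\newcommand{\Hscr}{\mathscr H}
\newcommand{\Fscr}{\mathscr F}
\newcommand{\Lmax}{L_{\max}}
\newcommand{\Lmin}{L_{\min}}
\newcommand{\Lplus}{L^{+}_{\max}}
\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
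\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}

\title[Viehweg hyperbolicity for $K$-trivial varieties]{Complete families of $K$-trivial varieties of finite height satisfy Viehweg hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f:X\to Y$ be a smooth projective family of varieties with trivial canonical bundle over a projective base, in characteristic $p>0$. Assume that one fiber has finite height, that is, is not Witt-supersingular. We prove that if $f$ has maximal variation, then $Y$ is of general type. This is the analogue of Viehweg's hyperbolicity conjecture for such families. It holds for every $p$ and in all dimensions, with no liftability or Torelli hypothesis, and it is false without the assumption on the height.

The proof rests on an inequality valid for every $F$-isocrystal: on a non-uniruled projective variety, a multiple of the canonical divisor dominates the divisor along which the Newton polygon jumps.
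\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the restrictions which a smooth family of varieties imposes on its base. Over the complex numbers these restrictions are strong, and they come from the curvature of variations of Hodge structure. In characteristic $p$ some of them fail. We show that, for varieties with trivial canonical bundle, the main one survives outside the Witt-supersingular locus.

\subsection{Hyperbolicity of moduli}

Let $f:X\to Y$ be a smooth family of complex polarized manifolds with ample or trivial canonical bundle. Suppose that $Y$ is smooth and projective, and that $f$ has maximal variation, meaning that its moduli map is generically finite. Viehweg conjectured that $Y$ is of general type. Viehweg and Zuo \cite{VZ} constructed a big subsheaf in a symmetric power of $\Omega_Y$. The conjecture and its logarithmic version were then proved through the work of Patakfalvi \cite{Pa12}, Campana--P\u{a}un \cite{CP} and Popa--Schnell \cite{PS}, among others.

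In characteristic $p$, Szpiro \cite{Sz} proved the corresponding statement for families of curves over a curve. On the other hand, Moret-Bailly \cite{MB} found non-isotrivial families of supersingular abelian surfaces over $\PP^1$. So when the fibers have trivial canonical bundle, some of them must be excluded.

\subsection{$K$-trivial varieties of finite height}
\label{sec-intro-height}

Let $Z$ be a smooth proper variety of dimension $d$ in characteristic $p$. It is \emph{$K$-trivial} if $\omega_Z\cong\Ocal_Z$. We say that such a $Z$ has \emph{finite height} if $H^d(Z,W\Ocal_Z)\otimes\QQ\neq0$. Otherwise it is called \emph{Witt-supersingular}.

Baudin, Patakfalvi and Zhang \cite[Theorem A]{BPZ} recently showed that a smooth projective family of $K$-trivial varieties with a fiber of finite height is isotrivial in two cases: when the smooth projective base $Y$ has virtually solvable fundamental group, and when it is birational to a smooth projective variety with $\mu_{\max}(\Omega)\leq0$. The second case is the analogue of the slope inequality of Viehweg and Zuo. They also showed that every Witt-supersingular principally polarized abelian variety moves in a non-isotrivial family over $\PP^1$, so finite height is the right hypothesis. Their results leave open the analogue of Viehweg's conjecture itself, as recalled in \cite[Remark 1.2]{BPZ}.

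\begin{question}
\label{q-main}
Let $f:X\to Y$ be a smooth family of polarized $K$-trivial varieties over a smooth projective base in characteristic $p$. Assume that $f$ has maximal variation and a fiber of finite height. Is $Y$ of general type?
\end{question}

We answer Question~\ref{q-main} affirmatively in Theorem~\ref{th-main}.

\begin{rmk}
As soon as $\dim Y\geq2$, being of general type is much stronger than having $\mu_{\max}(\Omega_Y)>0$. For example, the product of an elliptic curve and a curve of genus two satisfies neither hypothesis of \cite{BPZ}. In characteristic zero one passes from slopes to bigness by the generic semipositivity of $\Omega_Y$, which can fail in characteristic $p$ even if $Y$ is not uniruled.
\end{rmk}

\subsection{Summary of the paper}

In \S\ref{sec-notation} we set up slopes with respect to an arbitrary positive functional on the class group, and we recall what we need about $F$-isocrystals. The results are stated in \S\ref{sec-results} and proved in \S\ref{sec-proof}.

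Let $\lambda$ be the Hodge line bundle of $f$. Let $D$ be the divisor where the Newton polygon of the middle crystalline cohomology jumps. Let $B$ be the sum of the polar divisors of a maximal set of algebraically independent moduli functions. The proof consists of four inequalities,
\[
\delta(B)\ \ll\ \delta(\lambda)\ \ll\ \delta(D)\ \ll\ \max\{0,\Lmax(\Omega_Y)\}\ \ll\ \delta(K_Y),
\]
with constants independent of the functional $\delta$. The last one requires $Y$ to be non-uniruled, which we deduce from the first three when the variation is maximal.

The inequalities are proved from right to left. In \S\ref{sec-cotangent} we follow the foliation method of Miyaoka and Shepherd-Barron, as developed by Langer \cite{La15} for large $p$. For $K_Y\equiv0$, it is noted in \cite[Remark 1.7(c)]{BPZ} that purely inseparable covers remove the restriction on $p$, granted resolution of singularities. We use such covers too, and we avoid resolution by N\'eron smoothening.

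In \S\ref{sec-jump} we bound the jump divisor. Constancy of Newton polygons was known on abelian varieties (Tsuzuki \cite{Ts}, D'Addezio \cite{DA}) and when $\mu_{\max}(\Omega_Y)\leq0$ \cite[Theorem C]{BPZ}. The idea of controlling the slopes of lattices under Frobenius descent comes from Esnault--Shiho \cite{ES}.

In \S\ref{sec-hasse} we use the higher Hasse invariants of van der Geer--Katsura \cite{GK}, which also underlie \cite{BPZ}. In \S\ref{sec-hodge} we combine the Frobenius trace method of Patakfalvi \cite{Pa14} and Patakfalvi--Zdanowicz \cite{PZ} with the universal basis argument of Viehweg and Koll\'ar \cite{Ko90}. Appendix~\ref{sec-app} checks that the tensor product theorem of Ramanan--Ramanathan holds in the generality used here.

\section{Notation and slope theory}
\label{sec-notation}

\subsection{Notation}

Let $k$ be an algebraically closed field of characteristic $p>0$. Varieties are integral. Throughout, $Y$ is a normal projective $k$-variety of dimension $n\geq1$, with function field $K$, smooth locus $Y^\circ$ and an ample divisor $H$. An open subset is \emph{big} if its complement has codimension at least two. We write $T_Y$ and $\Omega_Y$ for the tangent and cotangent bundles of $Y^\circ$, and $F$ for the absolute Frobenius.

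A class in $\Cl(Y)_\QQ$ is \emph{$\QQ$-effective} if a positive multiple of it is effective. A class $B$ is \emph{pseudo-effective} if $B+\varepsilon H$ is $\QQ$-effective for all rational $\varepsilon>0$. It is \emph{big} if $B-\varepsilon H$ is $\QQ$-effective for some $\varepsilon>0$. By Kodaira's lemma, this amounts to $B$ having Iitaka dimension $n$.

\subsection{Degrees}

A \emph{degree} on $Y$ is a nonzero homomorphism $\delta:\Cl(Y)\to\RR$ which is nonnegative on effective divisors. Every class lies between two multiples of $H$, so $\delta(H)>0$.

\begin{lemma}
\label{lem-duality}
A class $B$ is pseudo-effective (resp.\ big) if and only if $\delta(B)\geq0$ (resp.\ $\delta(B)>0$) for every degree $\delta$.
\end{lemma}

\begin{proof}
The conditions are clearly necessary. Put $t(B)=\sup\{t\in\QQ: B-tH\text{ is $\QQ$-effective}\}$. The function $t$ is finite, superadditive and positively homogeneous on $\Cl(Y)_\QQ$. Given $B$, the Hahn--Banach theorem provides a $\QQ$-linear map $\delta\geq t$ with $\delta(B)=t(B)$. This $\delta$ is a degree, so the conditions are sufficient.
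\end{proof}

\subsubsection{Inseparable models}
\label{sec-insep}
Let $\pi:Y'\to Y''$ be a finite, surjective, purely inseparable morphism of normal projective varieties. Then $\pi^*$ identifies their rational class groups and their $\QQ$-effective classes. We use it to identify degrees on $Y'$ with degrees on $Y''$. Each of the two varieties is finite over a Frobenius twist of the other, so one is uniruled if and only if the other is.

The morphisms $\pi$ with $k(Y')^p\subset k(Y'')$ correspond to the \emph{foliations} on $Y'$. These are the saturated subsheaves $\Fscr\subset T_{Y'}$ closed under brackets and $p$-th powers, and the correspondence is $\Fscr=T_{Y'/Y''}$. One has \cite{Ek}
\begin{equation}
\label{eq-foliation}
K_{Y'}=\pi^*K_{Y''}+(p-1)c_1(\Fscr).
\end{equation}

\subsection{Slopes}

\subsubsection{Bundles}
Fix a degree $\delta$. By a \emph{bundle} we mean a vector bundle on a big open subset of the normalization of $Y$ in a finite extension $K'\subset K^{\perf}$ of $K$. We freely shrink the open subset and enlarge $K'$. With this convention, the subbundles of $E$ correspond to the subspaces of its fiber over $K^{\perf}$. Put $\deg E=\delta(c_1(E))$ and $\mu(E)=\deg E/\rk E$. As in \cite{La04}, set
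\[
\Lmax(E)=\sup_{0\neq S\subset E}\mu(S),\qquad \Lmin(E)=-\Lmax(E^\vee),\qquad \Lplus(E)=\max\{0,\Lmax(E)\}.
\]
These numbers are finite, because $E$ embeds in a sum of copies of some $\Ocal(mH)$.

\subsubsection{Elementary properties}
The following facts are immediate from the definitions.
\begin{itemize}
\item If there is a nonzero map $E\to E'$, then $\Lmin(E)\leq\Lmax(E')$. If the map is generically surjective, then $\Lmin(E)\leq\Lmin(E')$. If it is injective, then $\Lmax(E)\leq\Lmax(E')$.
\item If $E$ is an extension of $E''$ by $E'$, then $\Lmax(E)\leq\max\{\Lmax(E'),\Lmax(E'')\}$.
\item Pullback by $F$ multiplies $\mu$, $\Lmax$ and $\Lmin$ by $p$.
\end{itemize}
If $E$ has rank $r$, additivity of the degree gives
\begin{equation}
\label{eq-spread}
\Lmax(E)-\mu(E)\leq r\,\bigl(\mu(E)-\Lmin(E)\bigr),\qquad
\mu(E)-\Lmin(E)\leq r\,\bigl(\Lmax(E)-\mu(E)\bigr).
\end{equation}

\subsubsection{The slope polygon}
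\label{sec-polygon}
Let $t_1\geq\dots\geq t_r$ be the slopes of the lowest concave polygon lying on or above all the points $(\rk S,\deg S)$, for $S\subset E$. Then $t_1=\Lmax(E)$, $t_r=\Lmin(E)$ and $\sum t_i=\deg E$. Suppose that $t_s>t_{s+1}$, and let $\eta>0$. Since the polygon has a vertex at $s$, some $S\subset E$ of rank $s$ has $\deg S>t_1+\dots+t_s-\eta$. Comparing $S$ with the subbundles that it contains and with those containing it gives
\begin{equation}
\label{eq-vertex}
\Lmin(S)\geq t_s-\eta,\qquad \Lmax(E/S)\leq t_{s+1}+\eta.
\end{equation}
In particular, every nonzero $E$ has a nonzero subbundle $S$ with $\Lmin(S)\geq\Lmax(E)-\eta$. (If all the $t_i$ are equal, take $S=E$.)

\begin{lemma}[Ramanan--Ramanathan]
\label{lem-tensor}
One has $\Lmax(E_1\otimes E_2)\leq\Lmax(E_1)+\Lmax(E_2)$. Dually, $\Lmin(E_1\otimes E_2)\geq\Lmin(E_1)+\Lmin(E_2)$.
\end{lemma}

The proof is recalled in Appendix~\ref{sec-app}.

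\subsection{$F$-isocrystals}

\subsubsection{The jump divisor}
\label{sec-def-jump}
An \emph{$F$-isocrystal} on $Y^\circ$ is a coherent crystal up to isogeny $\Mscr$, together with an isomorphism $\varphi:F^*\Mscr\to\Mscr$. Over an affine open with a smooth $p$-adic lift $R$, a coherent crystal is a finite $R$-module with an integrable, topologically quasi-nilpotent connection.

By the theorem of Grothendieck--Katz \cite[Theorem 3.12]{Ke}, the Newton polygon of $\Mscr$ at any point lies on or above the generic one and has the same endpoints. Moreover the two agree exactly on a dense open subset $U\subset Y^\circ$. The \emph{jump divisor} $D(\Mscr)$ is the sum of the prime divisors of $Y$ which do not meet $U$.

\subsubsection{Lattices}
\label{sec-lattices}
A \emph{lattice} is a locally free subcrystal $M\subset\Mscr$ which spans $\Mscr$, defined over a big open subset of $Y^\circ$. The reflexive hull of any coherent subcrystal spanning $\Mscr$ is a lattice, since reflexive modules over two-dimensional regular local rings are free. Inclusions between lattices can be tested at the generic point of $Y$.

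Write $\overline M=M/pM$ and $\Phi M=\varphi(F^*M)$. Then $\Phi M$ is a lattice, and $\overline{\Phi M}\cong F^*\overline M$ with its canonical connection, whose $p$-curvature is zero. We claim that
\begin{equation}
\label{eq-degree-zero}
\deg\overline M=0.
\end{equation}
Indeed, if $pM\subset M'\subset M$, then the kernel and the cokernel of $\overline{M'}\to\overline M$ are both isomorphic to $M/M'$. Any two lattices are joined by a chain of such steps, so $\deg \overline M$ does not depend on $M$. Comparing $M$ with $\Phi M$ gives $\deg\overline M=p\deg\overline M$.

\section{The Hodge bundle, the variation and the main result}
\label{sec-results}

\subsection{Families of $K$-trivial varieties}

\subsubsection{The Hodge bundle}
A \emph{$K$-trivial family} over $Y$ is a smooth proper morphism of schemes $f:X\to Y$ whose geometric fibers are $K$-trivial varieties of dimension $d$, together with a line bundle $A$ on $X$ which is ample on the generic fiber. Its \emph{Hodge bundle} is $\lambda=f_*\omega_{X/Y}$. By Grauert's theorem and duality, $\lambda$ is a line bundle, $\omega_{X/Y}\cong f^*\lambda$ and $R^df_*\Ocal_X\cong\lambda^{-1}$, compatibly with base change.

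\subsubsection{The variation}
The \emph{variation} $\Var(f)$ is the largest integer $v$ with the following property: there is a dense open $Y_1\subset Y$ such that, for all $y\in Y_1(k)$, the closure of the set
\[
\{y'\in Y_1(k):(X_{y'},A_{y'})\cong(X_y,A_y)\}
\]
has dimension at most $n-v$. The family has \emph{maximal variation} if $\Var(f)=n$. Replacing $A$ by a power does not change $\Var(f)$, because a line bundle on $X_y$ has only finitely many $m$-th roots for each $m$.

\subsubsection{The crystalline cohomology}
\label{sec-crys}
The relative crystalline cohomology of $f$ in degree $d$ is an $F$-isocrystal $\Mscr_f$ on $Y^\circ$, whose fiber at a geometric point $y$ is $H^d_{\mathrm{crys}}(X_y)\otimes\QQ$ (Ogus \cite[\S3]{Og}; see also \cite[Theorem 2.2]{BPZ}). The part of this fiber with slopes in $[0,1)$ is $H^d(X_y,W\Ocal)\otimes\QQ$ \cite[II.3.5]{Il}. So $X_y$ has finite height if and only if its Newton polygon has a slope less than $1$.

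\subsection{Main result}

\begin{theorem}
\label{th-main}
Let $Y$ be a normal projective variety over $k$. Let $f:X\to Y$ be a $K$-trivial family with at least one fiber of finite height.
\begin{enumerate}
\item\label{item-slope} There is a constant $c$ such that $\delta(\lambda)\leq c\,\Lplus(\Omega_Y)$ for every degree $\delta$.
\item\label{item-arakelov} Assume that $Y$ is not uniruled. Then there are a rational $\varepsilon>0$ and an effective divisor $B$ of Iitaka dimension at least $\Var(f)$ such that $K_Y-\varepsilon\lambda$ and $K_Y-\varepsilon B$ are pseudo-effective.
\item\label{item-viehweg} If $f$ has maximal variation, then $Y$ is not uniruled and $K_Y$ is big. In particular, if $Y$ is smooth, it is of general type.
\end{enumerate}
\end{theorem}

The crystalline input holds with no reference to a family.

\begin{theorem}
\label{th-jump}
Let $\Mscr$ be an $F$-isocrystal on $Y^\circ$. There is an integer $c>0$, depending only on $p$ and on the generic Newton polygon of $\Mscr$, with the following properties.
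\begin{enumerate}
\item\label{item-jump-slope} For every degree $\delta$, one has $\delta(D(\Mscr))\leq c\,\Lplus(\Omega_Y)$.
\item\label{item-jump-canonical} If $Y$ is not uniruled, then $cn^2K_Y-D(\Mscr)$ is pseudo-effective.
\end{enumerate}
\end{theorem}

\begin{corollary}
\label{cor-big-jump}
A smooth projective variety carrying an $F$-isocrystal with big jump divisor is of general type.
\end{corollary}

\begin{rmk}
The moduli map in Theorem~\ref{th-main} may be inseparable, and its Kodaira--Spencer map may vanish. Nothing is assumed about the Hodge--de Rham spectral sequence of the fibers, or about torsion in their crystalline cohomology.
\end{rmk}

\begin{rmk}
We treat only complete bases. The logarithmic statement is false without a further hypothesis on the ramification at infinity: in characteristic $2$, the equation $y^2+xy=x^3+t$ defines a non-isotrivial smooth family of ordinary elliptic curves over $\mathbf G_m$.
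\end{rmk}

\subsection{Examples}

\subsubsection{K3 surfaces and Calabi--Yau varieties}
Suppose that $d\geq2$ and $H^i(X_y,\Ocal)=0$ for $0<i<d$. Then finite height has its usual meaning, namely that the Artin--Mazur formal group has finite height. So a smooth projective variety is of general type if it carries a maximally varying smooth family of K3 surfaces which are not all supersingular, or of Calabi--Yau varieties which are not all of infinite height.

\subsubsection{Abelian varieties}
An abelian variety of dimension $g$ has finite height if and only if its $p$-rank is at least $g-1$ \cite[Remark 1.6]{BPZ}. Families as in Theorem~\ref{th-main}\ref{item-viehweg} exist with $n=g-1$ for every $g\geq2$: take a general complete intersection in the Satake compactification of a fine moduli space, whose boundary has codimension $g$.

\subsubsection{The Witt-supersingular case}
Pull back the family of \cite{MB} along a finite map from an elliptic curve to $\PP^1$. The result has maximal variation and $\deg\lambda>0$. So all three parts of Theorem~\ref{th-main} fail without the hypothesis on the height.

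\section{Proof of the main result}
\label{sec-proof}

\subsection{General lemmas on non-uniruled varieties}
\label{sec-cotangent}

The next lemma is standard for smooth varieties. We need it for inseparable models of $Y$, which are singular in general.

\begin{lemma}
\label{lem-psef}
If $Y$ is not uniruled, then $K_Y$ is pseudo-effective.
\end{lemma}

\begin{proof}
Both properties are insensitive to extending $k$, so we may assume $k$ uncountable. Choose a birational morphism $\pi:Y_1\to Y$ from a normal projective variety with two properties: $\pi^*\Omega_{Y/k}$ has a locally free quotient $Q$ of rank $n$, and the $n$-th Fitting ideal of $\Omega_{Y/k}$ generates an invertible ideal $\Ocal(-E)$. The divisor $E$ lies over the singular locus. Hence the Cartier divisor $G=c_1(Q)+nE$ pushes forward to $K_Y$.

Suppose that $K_Y$ is not pseudo-effective. Then neither is $G$. On a projective variety, a Cartier divisor which is nonnegative on all covering families of curves is pseudo-effective (\cite{BDPP}; see \cite[Theorem 2.22]{FL} for arbitrary characteristic). So for general $y\in Y^\circ$ there are a smooth projective curve $C$, a point $c_0\in C$ and a nonconstant map $g:C\to Y$ with $g(c_0)=y$, whose lift to $Y_1$ satisfies $G\cdot C<0$.

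View $g$ as a section of $C\times Y\to C$. Its conormal sheaf is $g^*\Omega_{Y/k}$. The torsion of this sheaf has length $E\cdot C$, and its torsion-free quotient is $Q|_C$. We now apply N\'eron's smoothening process \cite[\S3.3]{BLR}. Let $c\in C$ be a point where there is torsion, with local ring $R$ and uniformizer $t$. Locally the total space is defined by an ideal $I\subset R[x_1,\dots,x_N]$, and the section is $x=0$. The conormal module is $R^N/\Lambda$, where $\Lambda$ consists of the linear parts of the elements of $I$. Blow up the point of the section over $c$. The section lifts to the chart $x=tx'$. For $u\in I$, the new ideal contains $u(tx')/t$. It also contains $u(tx')/t^2$ if the linear part of $u$ is divisible by $t$. So the new module of linear parts contains $\Lambda+t^{-1}(\Lambda\cap tR^N)$, and it has the same saturation as $\Lambda$. Therefore the length of the torsion drops, while the degree of the torsion-free quotient increases by $n$.

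After at most $E\cdot C$ such steps the conormal sheaf is locally free of rank $n$. The total space is then smooth over $C$ along the section, and the normal bundle $\mathscr N$ satisfies
\[
\deg\mathscr N\geq-c_1(Q)\cdot C-nE\cdot C=-G\cdot C>0.
\]
Base change by the $e$-th Frobenius of $C$. The sections with the given value at $c_0$ form a space of dimension at least
\[
\chi\bigl(F^{e*}\mathscr N(-c_0)\bigr)=p^e\deg\mathscr N-n\cdot\mathrm{genus}(C)
\]
at our section \cite[II.1]{Ko96}. This is positive for large $e$. So $g\circ F^e$ deforms nontrivially with the image of $c_0$ fixed. By Mori's bend-and-break lemma, which holds on any projective variety \cite[Proposition 3.1]{De}, there is a rational curve through $y$. Since $y$ is general and $k$ is uncountable, $Y$ is uniruled.
\end{proof}

\begin{lemma}
\label{lem-cotangent}
If $Y$ is not uniruled, then $\Lplus(\Omega_Y)\leq n^2\delta(K_Y)$ for every degree $\delta$.
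\end{lemma}

\begin{proof}
Put $\kappa=\delta(K_Y)$. By Lemma~\ref{lem-psef} and \S\ref{sec-insep}, the canonical divisor of every inseparable model of $Y$ has nonnegative degree. In particular $\kappa\geq0$. Let $t_1\geq\dots\geq t_n$ be the slopes of $T_Y$, so that $\sum t_i=-\kappa$. It suffices to prove that $t_1\leq(n-1)\kappa$, for then
\[
\Lmax(\Omega_Y)=-t_n=\kappa+t_1+\dots+t_{n-1}\leq n^2\kappa.
\]

We may assume $t_1>0$. Since $t_n\leq0$, there is an $s<n$ such that
\[
\gamma:=t_s-\max\{t_{s+1},0\}\geq t_1/(n-1).
\]
Let $0<\eta<\gamma/3$ and choose $S\subset T_Y$ of rank $s$ as in \eqref{eq-vertex}. We show that $\kappa\geq\gamma-2\eta$. Letting $\eta$ tend to $0$ then finishes the proof.

\emph{Case 1: $S$ is defined over $K$.} By Lemma~\ref{lem-tensor}, the bundles $S\otimes S$ and $F^*S$ both have $\Lmin\geq2(t_s-\eta)>\Lmax(T_Y/S)$. So the maps to $T_Y/S$ induced by the bracket and by the $p$-th power vanish, and $S$ is a foliation. Applying \eqref{eq-foliation} to $Y\to Y/S$ gives
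\[
\kappa=\delta(K_{Y/S})+(p-1)\deg S\geq\gamma-\eta.
\]

\emph{Case 2: $S$ is not defined over $K$.} Let $e\geq0$ be maximal such that the subspace $F^{e*}S$ of $F^{e*}T_Y$ is not defined over $K$. Its field of definition $K'$ satisfies $K'^p\subset K\subsetneq K'$. Let $Y'$ be the normalization of $Y$ in $K'$, and let $\Fscr=T_{Y'/Y}\neq0$. The subbundle $F^{e*}S$ defines a $Y$-morphism from a big open subset of $Y'$ to the Grassmann bundle of $F^{e*}T_Y$. Its differential is a map
\[
F^{e*}\bigl(S\otimes(T_Y/S)^\vee\bigr)\longrightarrow\Fscr^\vee .
\]
This map is generically surjective, because $K'$ is generated over $K$ by the affine Grassmann coordinates. By Lemma~\ref{lem-tensor}, $\Lmin(\Fscr^\vee)\geq p^e(\gamma-2\eta)>0$. Now \eqref{eq-foliation} gives
\[
\kappa=\delta(K_{Y'})+(p-1)\deg\Fscr^\vee\geq\gamma-2\eta.\qedhere
\]
\end{proof}

\subsection{Lattice-theoretic analysis of the jump divisor}
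\label{sec-jump}

Call a lattice $M$ \emph{stable} if $\Phi M\subset M$. We show that some stable lattice has small $\Lmax(\overline M)$, whereas a jump of the Newton polygon forces $\Lmax(\overline M)$ to be large for all of them. We begin with a case of Berthelot's Frobenius descent \cite{Be}, for which there is a short direct proof.

\begin{lemma}
\label{lem-descent}
Let $N$ be a lattice in $F^*\Mscr$ such that $\overline N$ has zero $p$-curvature. Then $N=F^*M'$ for a unique lattice $M'$ in $\Mscr$.
\end{lemma}

\begin{proof}
Uniqueness follows from faithful flatness, so the question is local. Choose a lift $R$ with invertible \'etale coordinates $x_1,\dots,x_n$, and the Frobenius lift $\sigma$ with $\sigma(x_i)=x_i^p$. Write $\theta_i$ for the action of $x_i\,\partial/\partial x_i$. Then
\[
\sigma^*\Mscr=\bigoplus_{a\in\{0,\dots,p-1\}^n}x^a\otimes\Mscr,\qquad
\theta_i(x^a\otimes m)=x^a\otimes(a_i+p\theta_i)m.
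\]
Since $\theta_i$ preserves some lattice, $p\theta_i$ is topologically nilpotent on $\Mscr$. So $\lim_j\theta_i^{p^j}$ acts on the summand indexed by $a$ as the Teichm\"uller lift of $a_i$. These limits preserve $N$, and the Teichm\"uller lifts are distinct modulo $p$. Hence $N$ is the sum of its intersections with the summands. As the $x^a$ are units, $N=\sigma^*M'$, where $M'=\{m:1\otimes m\in N\}$. By faithful flatness, $M'$ is a finite projective $R$-module.

The operator $p\theta_i$ preserves $M'$ and induces a nilpotent operator $u$ on $M'/pM'$. The vanishing of the $p$-curvature of $\overline N$ gives $u^p=u$. So $u=0$, that is, $\theta_iM'\subset M'$. Quasi-nilpotence is inherited from $\Mscr$, so $M'$ is a subcrystal.
\end{proof}

\begin{lemma}
\label{lem-upper}
Assume that the generic Newton slopes of $\Mscr$ are nonnegative, with sum $b$. Then stable lattices exist, and for every degree $\delta$,
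\[
\inf_{M\text{ stable}}\Lmax(\overline M)\leq2b\,\Lplus(\Omega_Y).
\]
\end{lemma}

\begin{proof}
Let $M_0$ be any lattice. By the Dieudonn\'e--Manin classification, the lattices $\Phi^jM_0$ for $j\geq0$ are bounded at the generic point. So the reflexive hull of $\sum_{j\leq J}\Phi^jM_0$ is stable for large $J$.

Let $M$ be stable. At the generic point, $M/\Phi M$ has length $b$. We define lattices $M=N_0\supset N_1\supset\cdots$ as follows. Let $\psi_j:\overline N_j\to\overline N_j\otimes F^*\Omega_Y$ be the $p$-curvature. Its kernel is a horizontal subbundle on a big open subset, and we let $N_{j+1}\subset N_j$ be its preimage. There is an exact sequence
\[
0\to\overline N_j/\ker\psi_j\xrightarrow{\ p\ }\overline N_{j+1}\to\ker\psi_j\to0.
\]
The first term embeds in $\overline N_j\otimes F^*\Omega_Y$. So Lemma~\ref{lem-tensor} gives
\[
\Lmax(\overline N_{j+1})\leq\Lmax(\overline N_j)+p\,\Lplus(\Omega_Y).
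\]

Since $\overline{\Phi M}$ has zero $p$-curvature, induction shows that $\Phi M\subset N_j$ for all $j$. The generic length of $N_j/\Phi M$ drops whenever $\psi_j\neq0$. Hence $\psi_j=0$ for some $j\leq b$. By Lemma~\ref{lem-descent}, $N_j=\Phi M'$ for a lattice $M'$. From $\Phi M\subset\Phi M'$ we get $M\subset M'$. Thus $\Phi M'\subset M\subset M'$, and $M'$ is stable. It satisfies
\[
p\,\Lmax(\overline{M'})=\Lmax(\overline N_j)\leq\Lmax(\overline M)+bp\,\Lplus(\Omega_Y).
\]
The infimum $\ell$ in the statement is nonnegative by \eqref{eq-degree-zero}, hence finite. We have shown that $p\ell\leq\ell+bp\,\Lplus(\Omega_Y)$, which gives the bound.
\end{proof}

\begin{lemma}
\label{lem-lower}
Assume that $\Mscr$ has rank $r$, and that its least generic Newton slope is $0$, with multiplicity one. Let $D$ be a reduced divisor at whose generic points all the Newton slopes are positive. Then every stable lattice $M$ satisfies
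\[
\delta(D)\leq rp^{r+1}\Lmax(\overline M).
\]
\end{lemma}

\begin{proof}
The map $\varphi$ induces $\overline\varphi:F^*\overline M\to\overline M$. At any point, the rank of its $r$-th iterate is the multiplicity of the slope $0$. So the saturation of the image of this iterate is a line subbundle $N\subset\overline M$, and $\overline\varphi$ induces a nonzero map $F^*N\to N$. This map vanishes along $D$, where $\overline\varphi$ is nilpotent. Hence $\delta(D)\leq-(p-1)\deg N$.

The nonzero map $F^{r*}\overline M\to N$ gives $\deg N\geq p^r\Lmin(\overline M)$. Finally, $-\Lmin(\overline M)\leq r\Lmax(\overline M)$ by \eqref{eq-spread} and \eqref{eq-degree-zero}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-jump}]
Let $(i,a)\in\mathbf Z^2$ be an interior vertex of the generic Newton polygon. Let $D_i$ be the sum of the prime divisors at whose generic point the Newton polygon passes strictly above $(i,a)$. A convex polygon which lies on or above the generic one and passes through all of its vertices coincides with it. Therefore $D(\Mscr)\leq\sum_iD_i$.

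The $F$-isocrystal $(\bigwedge^i\Mscr,\ p^{-a}\bigwedge^i\varphi)$ and the divisor $D_i$ satisfy the hypotheses of Lemmas~\ref{lem-upper} and~\ref{lem-lower}. So $\delta(D_i)\leq2brp^{r+1}\Lplus(\Omega_Y)$, where $b$ and $r$ depend only on $i$ and on the generic Newton polygon of $\Mscr$. Summing over $i$ proves~\ref{item-jump-slope}. Part~\ref{item-jump-canonical} follows by Lemmas~\ref{lem-cotangent} and~\ref{lem-duality}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-big-jump}]
If the variety were uniruled, a general member of a covering family of rational curves would meet both the big divisor $D(\Mscr)$ and the open set $U$ of \S\ref{sec-def-jump}. We would obtain an $F$-isocrystal on $\PP^1$ with nonzero jump divisor, contrary to Theorem~\ref{th-jump}\ref{item-jump-slope}. So Theorem~\ref{th-jump}\ref{item-jump-canonical} applies, and the canonical divisor is big.
\end{proof}

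\subsection{The Hasse invariant}
\label{sec-hasse}

\begin{lemma}
\label{lem-hasse}
Let $f$ be a $K$-trivial family with a fiber of finite height. Then a positive multiple of $\lambda$ is linearly equivalent to a divisor supported on $D(\Mscr_f)$.
\end{lemma}

\begin{proof}
Let $U\subset Y^\circ$ be the open set where the Newton polygon of $\Mscr_f$ is generic. Let $h$ be the number of its slopes which are less than $1$, counted with multiplicity. Then $h\geq1$: apply Grothendieck--Katz on the normalization of a curve joining $U$ to a point with fiber of finite height. We show that $\lambda^{p^h-1}$ is trivial on $U$.

First fix $y\in U(k)$, and put $N=H^d(X_y,W\Ocal)$, with its operators $F$ and $V$. Since $d$ is the top degree, $H^d(X_y,W_m\Ocal)=N/V^mN$. The module $N$ is the limit of these quotients, and $N/VN$ has dimension one. Let $e$ lift a basis of $N/VN$, so that every element of $N$ has the form $\sum_i V^i[a_i]e$. By \S\ref{sec-crys}, $N\otimes\QQ$ has dimension $h>0$. This has two consequences. First, $V^iN\neq V^{i+1}N$ for all $i$, since otherwise $N$ would have finite length. So each map $V^i:N/VN\to V^iN/V^{i+1}N$ is bijective. Second, $Fe\neq0$, since otherwise $F$ and $p=VF$ would vanish on $N$.

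Define $h'$ by $Fe\in V^{h'-1}N\smallsetminus V^{h'}N$. Then $p$ maps each graded piece $V^iN/V^{i+1}N$ bijectively to the one of index $i+h'$. So $p$ is injective with image $V^{h'}N$, and $N$ is free of rank $h'$ over $W(k)$. Thus $h'=h$. It follows that the rule
\[
Fx\equiv V^{h-1}\alpha_y(\overline x)\pmod{V^hN}
\]
defines a $p^h$-linear bijection $\alpha_y$ of $N/VN=H^d(X_y,\Ocal)$.

Now put $\Hscr_m=R^df_*W_m\Ocal_X|_U$. There are exact sequences
\[
\Hscr_1\xrightarrow{V^{m-1}}\Hscr_m\longrightarrow\Hscr_{m-1}\longrightarrow0,
\]
compatible with restriction to the fibers. Here $\Hscr_1=\lambda^{-1}|_U$ is a line bundle on a reduced scheme, and $V^{m-1}$ is injective on the cohomology of every closed fiber. By induction on $m$, a local section of $\Hscr_m$ which restricts to zero on all closed fibers is zero.

Given a local section $s$ of $\Hscr_1$, lift it locally to a section $x$ of $\Hscr_h$. The image of $Fx$ in $\Hscr_{h-1}$ vanishes on all closed fibers, so it is zero. Hence locally $Fx=V^{h-1}\alpha(s)$, where $\alpha(s)$ is a section of $\Hscr_1$ with values $\alpha_y(s(y))$. These values determine $\alpha(s)$. So $\alpha$ is a well-defined $p^h$-linear endomorphism of $\Hscr_1$ which is bijective on fibers. It gives an isomorphism $\Hscr_1^{\otimes p^h}\cong\Hscr_1$.
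\end{proof}

\subsection{Positivity of the Hodge bundle}
\label{sec-hodge}

No hypothesis on the height is needed in this subsection. We write $x\ll y$ if $x\leq cy$ for a constant $c>0$ independent of $\delta$.

\begin{proposition}
\label{prop-hodge}
Let $f$ be a $K$-trivial family over $Y$. There is an effective divisor $B$ of Iitaka dimension at least $\Var(f)$ such that $\delta(B)\ll\delta(\lambda)$. In particular, $\lambda$ is big if $f$ has maximal variation.
\end{proposition}

\subsubsection{The Frobenius trace}
\label{sec-trace}
Let $Z$ be the geometric generic fiber of $f$, and let $\mathscr B$ be the kernel of the surjective trace map $F_*\omega_Z\to\omega_Z$. After replacing $A$ by a power, we may assume that $A$ is very ample on $Z$, that its section ring is generated in degree one, and that $H^1(Z,\mathscr B\otimes A^j)=0$ for all $j\geq1$. These conditions pass to all powers of $A$.

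Let $E_j=f_*A^j$, viewed as a bundle. Let $q=p^e$. The trace of the $e$-th relative Frobenius of $f$, together with flat base change on $Y^\circ$, gives a map
\[
\tau_q:\lambda\otimes E_q\longrightarrow F^{e*}(\lambda\otimes E_1).
\]
On $Z$ it is the composite of the traces $H^0(\omega_Z\otimes A^{p^{i+1}})\to H^0(\omega_Z\otimes A^{p^i})$ for $0\leq i<e$. These are surjective by the choice of $A$, so $\tau_q$ is generically surjective.

\begin{lemma}
\label{lem-trace}
There is a $q_0$ with the following property. For each nonzero $s\in H^0(Z,A)$, there is a power $q$ of $p$ with $p\leq q\leq q_0$ such that $\tau_q$ remains surjective on the subspace $s\cdot H^0(Z,\omega_Z\otimes A^{q-1})$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the divisor of $s$. Choose $a\geq1$ such that $p^a$ exceeds the multiplicity of $\Gamma$ at every point. Since $Z$ is smooth, a local equation of $\Gamma$ is then part of a local basis of $F^a_*\Ocal_Z$. So the trace $F^a_*(\omega_Z(-\Gamma))\to\omega_Z$ is surjective. By Serre vanishing, it is surjective on global sections after twisting by $A^{p^j}$ for large $j$. Composing with $\tau_{p^j}$ shows that $q=p^{a+j}$ works for $s$.

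For fixed $q$, the condition is open in $s$. These open sets cover the projective space of sections, so finitely many of them suffice.
\end{proof}

\begin{lemma}
\label{lem-spread}
One has $\delta(\lambda)\geq0$. Moreover, for every fixed $j\geq1$ and every fixed power $q$ of $p$,
\[
\Lmax(E_j)-\Lmin(E_j)\ll\delta(\lambda),\qquad \mu(E_q)-q\,\mu(E_1)\ll\delta(\lambda).
\]
\end{lemma}

\begin{proof}
Put $u=\Lmax(E_1)$ and $\ell=\Lmin(E_1)$. Given $\eta>0$, choose a nonzero $S\subset E_1$ with $\Lmin(S)\geq u-\eta$ (\S\ref{sec-polygon}). By Lemma~\ref{lem-trace}, there is a $q'=p^e$ with $p\leq q'\leq q_0$ for which the composite
\[
\lambda\otimes S\otimes E_1^{\otimes(q'-1)}\longrightarrow\lambda\otimes E_{q'}\longrightarrow F^{e*}(\lambda\otimes E_1)
\]
is generically surjective. By Lemma~\ref{lem-tensor},
\[
\delta(\lambda)+u-\eta+(q'-1)\ell\leq q'\bigl(\delta(\lambda)+\ell\bigr),
\]
that is, $u-\ell-\eta\leq(q'-1)\delta(\lambda)$. Since $u\geq\ell$ and $\eta$ is arbitrary, we get $\delta(\lambda)\geq0$ and $u-\ell\leq q_0\,\delta(\lambda)$. The same argument with $A^j$ in place of $A$ treats $E_j$.

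The generic surjectivity of $\tau_q$ gives $\Lmin(E_q)\leq q\Lmin(E_1)+(q-1)\delta(\lambda)$. Together with the first estimate for $j=q$, this proves the second.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-hodge}]
Choose a power $q$ of $p$ such that $Z$, embedded by $A$, is cut out by forms of degree $q$. Let $r=\rk E_1$ and $r'=\rk E_q$. Let $\mathrm{Gr}$ be the Grassmannian of $r'$-dimensional quotients of $\Sym^qk^r$. For $y$ in a dense open subset $Y_1\subset Y$, a basis of $H^0(X_y,A_y)$ determines a point of $\mathrm{Gr}$, and this point determines the embedded variety $X_y$. We obtain a $GL_r$-equivariant map to $\mathrm{Gr}$ from the frame bundle of $E_1|_{Y_1}$. Let $\Sigma$ be the closure of its image.

By Rosenlicht's theorem \cite{Ro}, a dense invariant open subset of $\Sigma$ has a geometric quotient. There results a dominant rational map from $Y$ to this quotient. If $y$ and $y'$ have the same image, then $(X_y,A_y)\cong(X_{y'},A_{y'})$. So the quotient has dimension at least $v=\Var(f)$. Hence there are algebraically independent $\phi_1,\dots,\phi_v\in K$ which come from invariant rational functions on $\Sigma$.

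Let $\phi$ be one of them, and let $P$ be its polar divisor on $Y$. On $\Sigma$, write $\phi=G_1/G_2$, where $G_1$ and $G_2$ are forms of the same degree $N$ in the Pl\"ucker coordinates. A homomorphism $w:\Ocal^r\to E_1$ induces a map $\bigwedge^{r'}\Sym^q\Ocal^r\to\det E_q$, which is homogeneous of degree $qr'$ in $w$. So $G_1$ and $G_2$ define sections $\widetilde G_1$ and $\widetilde G_2$, regular on a big open subset of $Y$, of the bundle
\[
\mathscr E=\Sym^{Nqr'}\bigl((E_1^\vee)^{\oplus r}\bigr)\otimes(\det E_q)^{\otimes N}.
\]
They satisfy $\widetilde G_2\neq0$ and $\widetilde G_1=\phi\,\widetilde G_2$. Therefore $\widetilde G_2$ vanishes along $P$, and $\delta(P)\leq\Lmax(\mathscr E)$.

A symmetric power is a quotient of a tensor power. So Lemmas~\ref{lem-tensor} and~\ref{lem-spread} give
\begin{align*}
\mu(\mathscr E)&=Nr'\bigl(\mu(E_q)-q\,\mu(E_1)\bigr)\ll\delta(\lambda),\\
\mu(\mathscr E)-\Lmin(\mathscr E)&\leq Nqr'\bigl(\Lmax(E_1)-\mu(E_1)\bigr)\ll\delta(\lambda).
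\end{align*}
By \eqref{eq-spread}, $\delta(P)\leq\Lmax(\mathscr E)\ll\delta(\lambda)$.

Let $B$ be the sum of the polar divisors of the $\phi_i$. Then $\delta(B)\ll\delta(\lambda)$. Since $1,\phi_1,\dots,\phi_v$ are sections of $\Ocal(B)$, the Iitaka dimension of $B$ is at least $v$. If $v=n$, then $B$ is big, and so is $\lambda$ by Lemma~\ref{lem-duality}.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{th-main}]
Lemma~\ref{lem-hasse} and Theorem~\ref{th-jump}\ref{item-jump-slope} give
\[
\delta(\lambda)\ll\delta(D(\Mscr_f))\ll\Lplus(\Omega_Y).
\]
This is~\ref{item-slope}.

Let $B$ be as in Proposition~\ref{prop-hodge}. If $Y$ is not uniruled, then Lemma~\ref{lem-cotangent} yields $\delta(B)\ll\delta(\lambda)\ll\delta(K_Y)$. By Lemma~\ref{lem-duality}, this is~\ref{item-arakelov}.

Finally, assume that $f$ has maximal variation. By Proposition~\ref{prop-hodge}, $\lambda$ is big. Write $\lambda\sim_\QQ\varepsilon H+E$ with $\varepsilon>0$ and $E$ effective. Suppose that $Y$ is uniruled. Then there is a nonconstant map $g:\PP^1\to Y$ whose image contains a point $y$ outside $E$ such that $X_y$ has finite height and $A_y$ is ample. We have $\deg g^*\lambda>0$. But~\ref{item-slope}, applied to the pullback of $f$ along $g$, gives $\deg g^*\lambda\leq0$, because $\Lplus(\Omega_{\PP^1})=0$. So $Y$ is not uniruled. By~\ref{item-arakelov}, $K_Y$ is the sum of a big class and a pseudo-effective class, hence is big. This proves~\ref{item-viehweg}.
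\end{proof}

\appendix
\section{The tensor product inequality}
\label{sec-app}

The argument of \cite{RR} uses only that the degree is additive and is nonnegative on effective divisors. We recall it, since it is usually stated for the degree given by a polarization.

\subsection{The instability flag}

Let $G=GL_{r_1}\times GL_{r_2}$ act linearly on a vector space $W$, everything being defined over $k$. Measure a cocharacter of $G$ by the sum of the squares of its weights on the two standard representations. Let $w$ be a nonzero unstable vector defined over a perfect extension of $k$. By Kempf \cite[Theorem 4.2]{Kem}, $w$ has an optimal destabilizing cocharacter $\nu$ defined over the same field. After a change of bases we may assume that $\nu$ is diagonal. Its centralizer is then a product of groups $GL_{r_{ij}}$, where $r_{ij}$ is the multiplicity of the weight $i$ in the $j$-th standard representation.

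Let $m$ be the least $\nu$-weight occurring in $w$, and let $w_m\in W_m$ be the corresponding component. By \cite[Proposition 1.12]{RR}, there are a homogeneous polynomial $P$ of some degree $N>0$ on $W_m$ and a rational number $c>0$ such that $P(w_m)\neq0$ and
\begin{equation}
\label{eq-semi-invariant}
P(gx)=\prod_{i,j}(\det g_{ij})^{ci}\,P(x)\qquad\text{for all } g=(g_{ij})\in\prod_{i,j}GL_{r_{ij}}.
\end{equation}
Semi-invariants commute with field extension, so we may take $P$ with coefficients in $k$.

\subsection{Proof of Lemma~\ref{lem-tensor}}

Let $S\subset E_1\otimes E_2$ be a subbundle of rank $s>0$. Apply the above over $K^{\perf}$ to the fiber $W$ of $\bigwedge^s(E_1\otimes E_2)$ and to a vector $w$ spanning $\det S$. This vector is unstable because of the scalar matrices.

Let $\Fil^iE_j$ be the subbundle spanned by the weights $\geq i$. These filtrations induce one on $\bigwedge^s(E_1\otimes E_2)$, and $\det S$ lies in its $m$-th step. Projecting to the $m$-th graded piece and applying $P$ gives a nonzero map of line bundles
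\[
(\det S)^{\otimes N}\longrightarrow\bigotimes_{i,j}(\det\gr^iE_j)^{\otimes ci}.
\]
The left side of \eqref{eq-semi-invariant} is a polynomial in the entries of $g$, so only weights $i\geq0$ occur in $E_1$ and $E_2$. Taking $g$ to be a scalar in one factor of $G$ shows that, for $j=1,2$,
\[
c\sum_{i\geq1}\rk\Fil^iE_j=c\sum_ii\,r_{ij}=Ns.
\]
Therefore
\[
N\deg S\leq c\sum_{j=1}^2\sum_{i\geq1}\deg\Fil^iE_j\leq Ns\bigl(\Lmax(E_1)+\Lmax(E_2)\bigr),
\]
as required.\qed

\begin{thebibliography}{BDPP}

\bibitem[BPZ]{BPZ} J. Baudin, Zs. Patakfalvi and Y. Zhang, \emph{Hyperbolicity of moduli spaces of $K$-trivial varieties in positive characteristic}, arXiv:2612.50888.

\bibitem[Be]{Be} P. Berthelot, \emph{$\mathscr D$-modules arithm\'etiques II. Descente par Frobenius}, M\'em. Soc. Math. Fr. 81 (2000).

\bibitem[BLR]{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{N\'eron models}, Springer, 1990.

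\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u{a}un and T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).

\bibitem[CP]{CP} F. Campana and M. P\u{a}un, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019).

\bibitem[DA]{DA} M. D'Addezio, \emph{Slopes of $F$-isocrystals over abelian varieties}, Doc. Math. 28 (2023).

\bibitem[De]{De} O. Debarre, \emph{Higher-dimensional algebraic geometry}, Springer, 2001.

\bibitem[Ek]{Ek} T. Ekedahl, \emph{Foliations and inseparable morphisms}, Proc. Sympos. Pure Math. 46, Part 2 (1987).

\bibitem[ES]{ES} H. Esnault and A. Shiho, \emph{Convergent isocrystals on simply connected varieties}, Ann. Inst. Fourier 68 (2018).

\bibitem[FL]{FL} M. Fulger and B. Lehmann, \emph{Zariski decompositions of numerical cycle classes}, J. Algebraic Geom. 26 (2017).

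\bibitem[GK]{GK} G. van der Geer and T. Katsura, \emph{On the height of Calabi--Yau varieties in positive characteristic}, Doc. Math. 8 (2003).

\bibitem[Il]{Il} L. Illusie, \emph{Complexe de de Rham--Witt et cohomologie cristalline}, Ann. Sci. \'Ec. Norm. Sup\'er. 12 (1979).

\bibitem[Ke]{Ke} K. Kedlaya, \emph{Notes on isocrystals}, J. Number Theory 237 (2022).

\bibitem[Kem]{Kem} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978).

\bibitem[Ko90]{Ko90} J. Koll\'ar, \emph{Projectivity of complete moduli}, J. Differential Geom. 32 (1990).

\bibitem[Ko96]{Ko96} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[La04]{La04} A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004).

\bibitem[La15]{La15} A. Langer, \emph{Generic positivity and foliations in positive characteristic}, Adv. Math. 277 (2015).

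\bibitem[MB]{MB} L. Moret-Bailly, \emph{Familles de courbes et de vari\'et\'es ab\'eliennes sur $\PP^1$}, Ast\'erisque 86 (1981).

\bibitem[Og]{Og} A. Ogus, \emph{$F$-isocrystals and de Rham cohomology II. Convergent isocrystals}, Duke Math. J. 51 (1984).

\bibitem[Pa12]{Pa12} Zs. Patakfalvi, \emph{Viehweg's hyperbolicity conjecture is true over compact bases}, Adv. Math. 229 (2012).

\bibitem[Pa14]{Pa14} Zs. Patakfalvi, \emph{Semi-positivity in positive characteristics}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

\bibitem[PZ]{PZ} Zs. Patakfalvi and M. Zdanowicz, \emph{The weak Beauville--Bogomolov decomposition in characteristic $p\geq0$}, arXiv:1912.12742.

\bibitem[PS]{PS} M. Popa and C. Schnell, \emph{Viehweg's hyperbolicity conjecture for families with maximal variation}, Invent. Math. 208 (2017).

\bibitem[RR]{RR} S. Ramanan and A. Ramanathan, \emph{Some remarks on the instability flag}, T\^ohoku Math. J. 36 (1984).

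\bibitem[Ro]{Ro} M. Rosenlicht, \emph{A remark on quotient spaces}, An. Acad. Brasil. Ci\^enc. 35 (1963).

\bibitem[Sz]{Sz} L. Szpiro, \emph{Sur le th\'eor\`eme de rigidit\'e de Parsin et Arakelov}, Ast\'erisque 64 (1979).

\bibitem[Ts]{Ts} N. Tsuzuki, \emph{Constancy of Newton polygons of $F$-isocrystals on Abelian varieties and isotriviality of families of curves}, J. Inst. Math. Jussieu 20 (2021).

\bibitem[VZ]{VZ} E. Viehweg and K. Zuo, \emph{Base spaces of non-isotrivial families of smooth minimal models}, in: Complex geometry (G\"ottingen, 2000), Springer, 2002.

\end{thebibliography}

\end{document}
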